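# Points of bounded height on bilinear complete intersections in $\mathbf P^2\times\cdots\times\mathbf P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture over $\mathbf Q$, with Peyre's constant, for every smooth complete intersection of bilinear forms in a product of projective planes whose anticanonical multidegree is positive. The main case is a cycle of $k$ equations in $k$ planes. This is a Fano variety of dimension $k$ and Picard rank $k$, cut out by $k$ quadrics in only $3k$ variables, well below the square-root barrier of the circle method. For $k=3$ we obtain the Fano threefolds of Mori–Mukai type 3-13. The proof writes the universal torsor as a tower of vector bundles, chosen according to the sizes of the variables.

## 1. Introduction

Let $k\ge3$, let $A_1,\dots,A_k$ be rational $3\times3$ matrices, and let $V\subset(\mathbf P^2_{\mathbf Q})^k$ be defined by
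$$x_1^TA_1x_2=x_2^TA_2x_3=\dots=x_k^TA_kx_1=0 .$$
We assume that $V$ is smooth of dimension $k$, as holds for general $A_j$ by Bertini's theorem. Its anticanonical bundle is $\mathcal O(1,\dots,1)$. One anticanonical height is $H=|x_1|\cdots|x_k|$, where the $x_j\in\mathbf Z^3$ are primitive. For an open set $U\subset V$, let $\mathcal N_U(B)$ count the points of $U(\mathbf Q)$ of height at most $B$. An open set is needed because $V$ contains divisors swept out by lines, and a rational line has $\gg B^2$ such points.

**Theorem 1.1.** *Let $U$ be the dense open set defined by (2.2). For every anticanonical height $H$ given by an adelic metric,*
$$\mathcal N_U(B)\sim\alpha(V)\,\omega_H(V(\mathbf A))\,B(\log B)^{k-1},$$
*where $\omega_H$ is Peyre's Tamagawa measure and*
$$\alpha(V)=\frac1{(k-1)!}\int_{\mathcal C}e^{-t_1-\dots-t_k}\,dt,\qquad \mathcal C=\{t\in\mathbf R^{\mathbf Z/k}:\ 0\le t_j\le t_{j-1}+t_{j+1}\}.$$
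*This is the formula predicted by Manin and Peyre [FMT, Pe]. The points are equidistributed in $V(\mathbf A)$ for $\omega_H$.*

**Theorem 1.2.** *Consider a smooth complete intersection in $(\mathbf P^2_{\mathbf Q})^k$ in which each equation is bilinear in two of the vectors, and $x_j$ occurs in $d_j\le2$ equations. It satisfies the Manin–Peyre conjecture on a dense open set, for the height $\prod|x_j|^{3-d_j}$.*

The condition $d_j\le2$ says exactly that the anticanonical multidegree is positive.

General results on multiprojective varieties have required many variables. Schindler [Sc] treated biprojective complete intersections, and Hochfilzer [Ho] lowered the number of variables for bilinear systems. Mignot [Mi] treated trilinear hypersurfaces in $(\mathbf P^n)^3$ for $n\ge28$, using the hyperbola method of Blomer and Brüdern [BB]. For $R$ quadrics defining a smooth projective variety, Rydin Myerson [RM] needs $9R$ variables; see Kim and Yeon [KY] for recent progress. Even square-root cancellation on the minor arcs would reach only $4R+1$ variables, and we have $3R$.

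Results beyond this barrier have concerned particular equations [BH, BMW] or varieties with a large group of automorphisms [FMT, BT, BBDG, TTT]. The varieties $V$ have moduli, and for general $A_j$ their connected automorphism group is a torus of dimension at most two. To my knowledge, Theorem 1.1 is new for general $V$ in every dimension $k\ge3$. We do not obtain an explicit error term.

The idea of choosing a fibration according to the relative sizes of the variables comes from [Sc, Mi, BH], and from Heath-Brown and Loughran [HL] for conic bundles. We iterate it, always eliminating the largest vector. The difficulty is that each elimination leaves a divisor condition joining two of the remaining vectors. We keep the divisors as coordinates, which makes every elimination linear.

Section 2 describes this procedure. Section 3 gives upper bounds that lose $B^\varepsilon$, and Section 4 shows that almost all of the lattices involved have short bases. Section 5 counts points with prescribed sizes $|x_j|$, in the spirit of [Pe2], when these sizes avoid finitely many walls. Section 6 bounds the contribution of the walls. Section 7 sums over the sizes and identifies the constant.

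Norms are Euclidean, $\tau$ is the divisor function, and implied constants may depend on $V$. We often use the following standard facts.

**(L)** A lattice of rank 2 has $O(1+\text{area}/\det)$ primitive points in a symmetric convex set. A lattice of rank 3 with successive minima $\mu_i$ has $O(1+P^2/\mu_1\mu_2+P^3/\det)$ primitive points of norm at most $P$.

## 2. First step

### 2.1. A normal form

Suppose $A_j$ is singular. Take $x_j$ and $x_{j+1}$ in its left and right kernels, and choose the other vectors in turn. This gives a singular point of $V$. So every $A_j$ is invertible.

After linear changes of variables, a point of $V$ is therefore a sequence $(x_j)_{j\in\mathbf Z}$ with
$$x_j\cdot x_{j+1}=0,\qquad x_{j+k}=s_jx_j,$$
where $s_j\in \mathrm{GL}_3(\mathbf Q)$ and $s_{j+1}=(s_j^T)^{-1}$. We write $s$ for the appropriate $s_j$, and call the $x_j$ *vertices*. Let $T\to V$ be the $\mathbf G_m^k$-torsor of such sequences of nonzero vectors. The Koszul complex gives $H^0(\mathcal O_V)=\mathbf Q$, so $V$ is geometrically irreducible.

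Define regular functions $g_j$ on $T$ by the first identity below. The second follows by expanding $(x_{j-1}\times x_{j+1})\times x_{j+2}$:
$$x_{j-1}\times x_{j+1}=g_jx_j,\qquad x_{j-1}\cdot x_{j+2}=g_jg_{j+1}.\tag{2.1}$$

**Lemma 2.1.** *If $k$ is even, $s$ has three distinct eigenvalues. If $k$ is odd, the quadratic form $x\cdot sx$ is nondegenerate.*

*Proof.* Suppose not. For $k$ even, there are nonzero $p,l$ with $sp=\lambda p$, $s^Tl=\lambda l$ and $p\cdot l=0$. For $k$ odd, take $p\neq0$ with $(s+s^T)p=0$, and put $l=sp$ and $\lambda=-1$. In both cases $\sum_{j<k}(-1)^jx_j\cdot x_{j+1}+\lambda^{-1}x_k\cdot sx_1$ has zero differential at $(p,l,p,l,\dots)\in T$. This contradicts smoothness. ∎

A *chain* is a finite sequence of nonzero vectors, each orthogonal to the next.

**Lemma 2.2.** *Let $2\le m<k$. On the variety of chains $x_{m+1},\dots,x_k$, put $x_0=s^{-1}x_k$. If $m$ is even, then $x_0\cdot x_{m+1}\not\equiv0$. If $m$ is odd, the locus $x_0\times x_{m+1}=0$ has codimension at least 2.*

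*Proof.* The map to pairs $([x_{m+1}],[x_k])$ is $\mathrm{GL}_3$-equivariant, so it suffices to check each orbit of pairs. The open orbit is clear. The closed orbit is the diagonal or the flag variety. For $m$ odd, the locus in it consists of the three eigenlines of $s$, or of the flags $(x,sx)$ with $x\cdot sx=0$. For $m$ even, the locus is proper because $x\cdot sx\not\equiv0$, or because $s$ is not scalar. ∎

Let $U$ be defined by the conditions
$$\begin{gathered}x_i\cdot x_j\ne0\ \ (3\le j-i\le k,\ j-i\text{ odd}),\qquad x_i\times x_j\ne0\ \ (2\le j-i\le k,\ j-i\text{ even}),\\ \text{and, if $k$ is even, no $x_j$ is orthogonal to an eigenvector of $s_{j+1}$.}\end{gathered}\tag{2.2}$$
Every chain of at most $k-2$ vertices extends to a point of $T$. So $U$ is dense, by Lemma 2.2 and (2.1).

### 2.2. Elimination

Fix sizes $P_j\ge1$ for the $x_j$, and give $g_j$ the size $G_j=P_{j-1}P_{j+1}/P_j$.

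Let $J\subset\mathbf Z/k$ be the set of vertices not yet eliminated. A *gap* is a maximal run of consecutive indices outside $J$. Its *ends* are the two adjacent vertices of $J$. It is odd or even according to its length. All our gaps will have length at least 2, and a gap of length 2 is called a *link*.

Let $Y_J$ be the following variety. Its coordinates are the vectors $x_j\neq0$ for $j\in J$, and two scalars $g_i,g_{i+1}$ for each link $\{i,i+1\}$. Its equations are $x_j\cdot x_{j+1}=0$ for neighbours in $J$, and $x_{i-1}\cdot x_{i+2}=g_ig_{i+1}$ for each link. Thus $Y_{\mathbf Z/k}=T$. The expected number of integer points of the given sizes is
$$W_J=\prod_{j\in J}P_j^{\,3-d_j},\qquad d_j=\#(\{j-1,j+1\}\cap J).$$

We pass from $J$ to a smaller set $J'$ by one of four *moves*. Let $b$ be a vertex of $J$ of largest size. If it has two neighbours in $J$, call them $a,c$, with $P_a\le P_c$. In every case $a,a'$ denote the ends of the new gap.

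| Move | Situation | Eliminated | Equations |
|---|---|---|---|
| A | $b$ has no neighbour | $x=b$ | $x\cdot a=ge,\ \ x\cdot a'=g'e'$ |
| B | $b$ has one neighbour $a$ | $x=b$ | $x\cdot a=0,\ \ x\cdot a'=g'e'$ |
| C | $b$ has two, and $c$ has no other | $b$ and $x=c$ | $a\cdot b=0,\ \ a\times x=gb,\ \ x\cdot a'=g'e'$ |
| D | $b$ has two, and $c$ has another, $a'$ | $b$ and $c$ | $a\times c=gb,\ \ b\times a'=ec$ |

The equation $x\cdot a'=g'e'$ and its two scalars are present only when the gap between $x$ and $a'$ is a link. We then let $g'$ be the link coordinate of smaller size, so that its size satisfies $G'\le(P_xP_{a'})^{1/2}$. The same applies to $x\cdot a=ge$ in move A. In move C the size of $g$ is $G=P_aP_c/P_b$.

In moves A, B and C we call $g,g'$ the *parameters*. Move D has no parameters. It creates a link, and $g,e$ are coordinates of $Y_{J'}$, with $a\cdot a'=ge$.

We continue until $J$ is empty. The one exception is $k=3$, where we stop after the first move, at the quadric $a\cdot sa=ge$, $a\ne0$.

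At the last stage put $Y_J^\circ=Y_J$. Going back up, let $Y'$ be the product of $Y^\circ_{J'}$ with the space of parameters. If there are two parameters, we remove the point $(0,0)$ from this space. Let $Y_J^\circ$ consist of the points of $Y_J$ over $Y'$ at which the ends of each odd gap are not proportional.

**Lemma 2.3.** *(a) The equations in the table define a vector bundle $E\to Y'$, and $Y_J^\circ=E\setminus Z$ for a closed set $Z$ containing no fibre. Over a point that satisfies (2.2) and has nonzero parameters, $Z$ has codimension at least 2 in the fibre.*

*(b) We have $\dim(Y_J\setminus Y_J^\circ)\le\dim Y_J^\circ-2$.*

*Proof.* (a) Over a point of $Y'$ the equations are linear. In moves A and C their rank can drop only if $g=g'=0$. In move B it can drop only if there is a link and $a\parallel a'$. This is excluded, since the new gap then has length 3.

In move D the solutions are parametrised by $c\in a'^\perp$ if $g\neq0$, by $b\in a^\perp$ if $e\ne0$, and by $c\parallel a$, $b\parallel a'$ if $g=e=0$. So they always form a plane. In all cases the table implies the required orthogonality relations.

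The set $Z$ is where an eliminated vector vanishes, or where $x$ is proportional to the other end of an odd gap. Its properties follow from this description. Note that in move C with $g=0$ we have $x\parallel a$. If the old gap is odd, so is the new one, and hence $a\nparallel a'$.

(b) The fibres of $Y_J\to Y_{J'}$ have constant dimension, and so do those of the map forgetting the link coordinates. Induction and Lemma 2.2 therefore handle everything except the locus $g=g'=0$. That locus has codimension at least 1 in every fibre. It has codimension 2 unless $a\parallel a'$ (move A) or $a\cdot a'=0$ (move C). ∎

A quadric cone of rank 5 is factorial. So, over $\overline{\mathbf Q}$, each $Y_J^\circ$ has trivial Picard group and only constant units, and the same holds for $T$. It follows that $\operatorname{Pic}\overline V=\mathbf Z^k$, with basis the hyperplane classes $h_j$, and that $T$ is a universal torsor.

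Each of these varieties has a volume form, unique up to $\mathbf Q^\times$, and has $p^{\dim}(1+O(p^{-2}))$ points modulo $p$. It therefore carries a canonical measure on its adelic points. Scaling the coordinates by their sizes multiplies the volume form of $Y_J^\circ$ by $W_J$.

**Convention.** We write as if $s\in\mathrm{GL}_3(\mathbf Z)$. In general, the $x_j$ with $j\notin[1,k]$ that we use are primitive up to factors from a fixed finite set, and the $g_j$ become integral after multiplication by a fixed integer. This changes every lattice below by a bounded index and every gcd by a bounded factor. Only the implied constants are affected.

## 3. Second step

**Lemma 3.1.** *Consider a union of at most $k$ chains, or a cycle with monodromy $s$ whose length $l$ satisfies $2\le l\le k$ and $l\equiv k\pmod 2$. Let $1\le P_j\le B^{O(1)}$. The number of such configurations of primitive vectors with $|x_j|\asymp P_j$, in which no vertex has two proportional neighbours, is $O(B^\varepsilon\prod P_j^{3-d_j})$.*

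*Proof.* Leave aside the cycle of length 2 for the moment. We apply the moves, ignoring old links, and show that each has $O(B^\varepsilon W_J/W_{J'})$ choices for the eliminated vectors. This is trivial for A and follows from (L) for B.

In move C there are $O(G)$ choices for $g\ne0$ and $O(P_b^2/P_a)$ for $b$. Then $x$ is determined modulo $\mathbf Za$, which leaves $O(P_c/P_a)$ choices.

In move D, the nonzero integer $a\cdot a'=ge$ has $O(B^\varepsilon)$ factorisations. Given $g$, the vector $c$ determines $b$ and lies in the lattice $a'^\perp\cap(\mathbf Za+g\mathbf Z^3)$, of determinant $|g||a'|$. On the plane $a'^\perp$, the map $c\mapsto a\times c$ has singular values $|a|$ and $|ge|/|a'|$. We have $|g|\ll G_b$ and $|e|\ll G_c$, so the region $|b|\ll P_b$, $|c|\ll P_c$ has area $\asymp|g|P_bP_c/P_a$. Thus
$$\frac{\text{area}}{\det}\asymp\frac{P_bP_c}{P_aP_{a'}}=\frac{W_J}{W_{J'}}\ge1,\tag{3.1}$$
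and (L) applies.

For a cycle $(a,u)$ of length 2, assume $P_a\le P_u$. Then $a\times sa=gu$ with $0<|g|\ll P_a^2/P_u$. Since $s$ has distinct eigenvalues, $a$ lies in $O(|g|^{1+\varepsilon})$ classes modulo $g$. For the same reason it lies within $O(|g|P_u/P_a)$ of an eigenline. This gives $O(B^\varepsilon P_u^2/P_a)$ vectors $a$ for each $g$, as required. ∎

The next lemma is a uniform version of Ekedahl's sieve; compare [Bh, §3].

**Lemma 3.2.** *Let $f_i\in\mathbf Z[z_1,\dots,z_r]$ be boundedly many polynomials of bounded degree, with coefficients of size $B^{O(1)}$ and common zero set of codimension at least 2. Let $c_0$ be the gcd of all their coefficients. In a centred box with sides between $B^\delta$ and $B^{O(1)}$, we have $0<\gcd_if_i(z)\le c_0B^\delta$ for all but a proportion $O(B^{-\delta'})$ of the points, where $\delta'>0$.*

*Proof.* Choose two integer combinations of the $f_i$ with bounded multipliers and no common factor over $\mathbf Q$. Taking resultants, we find for each $j$ a nonzero $R_j$ in the ideal of the $f_i$, independent of $z_j$ and with coefficients $B^{O(1)}$. Discard the points where some $R_j$ vanishes.

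Let $c_j$ be the gcd of the coefficients of the polynomials $f_i(z_1,\dots,z_j,Z_{j+1},\dots,Z_r)$. If $c_r>c_0B^\delta$, then some $m=c_j/c_{j-1}$ exceeds $B^{\delta/r}$. Fix every coordinate except $z_j$. As $m\mid R_j(z)$, there are $O(B^\varepsilon)$ possibilities for $m$.

For each of them, $z_j$ is a common root modulo $m$ of polynomials of degree at most $n=O(1)$ whose coefficients together have gcd 1. So $m$ divides the Vandermonde determinant of any $n+1$ such roots. An interval of length $m^{1/(n+1)^2}$ therefore contains at most $n$ of them. ∎

Fix $\eta>0$. We call the sizes *regular* if
$$B^\eta\le P_j\le B^2,\qquad G_j\ge B^\eta,\qquad \max(P_i/P_j,\,P_j/P_i)\ge B^\eta\quad(i\ne j).$$
We assume this until the end of Section 5, and take $\delta>0$ small in terms of $\eta$. A set is *negligible* if its cardinality is $O(B^{-\delta'})$ times the expected total, for some $\delta'>0$ independent of the sizes.

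Let $\mathcal Y_J$ be the set of integer points of $Y_J$ with $x_j$ primitive, $|x_j|\asymp P_j$ and $|g_i|\ll G_i$, which satisfy the conditions in (2.2) that involve only $J$. By the proof of Lemma 3.1, the fibres of $\mathcal Y_J\to\mathcal Y_{J'}$ have $O(B^\varepsilon W_J/W_{J'})$ elements. So preimages of negligible sets are negligible.

A *base point* for the move $J\to J'$ is a point of $\mathcal Y_{J'}$ together with nonzero integer parameters $|g|\ll G$, $|g'|\ll G'$. It is *exceptional* if one of the following holds.

1. The new gap is odd, and the primitive vector $u\parallel a\times a'$ has $|u|<P_aP_{a'}B^{-\delta}$.
2. Some parameter is less than $B^{-\delta}$ times its size in absolute value.
3. There are two parameters, and $\gcd(g,g')>B^\delta$.

**Lemma 3.3.** *The exceptional base points are negligible, and so are the points of $\mathcal Y_J$ above them.*

*Proof.* In case 1, insert $u$ as a vertex between $a$ and $a'$. No vertex then has proportional neighbours. Indeed, if $u$ were proportional to the other neighbour of $a$, that neighbour would be orthogonal to $a'$, contrary to (2.2). If $J'$ is a single vertex, we use the last condition in (2.2) instead. Lemma 3.1 bounds the number of these configurations by $B^{\varepsilon-\delta}W_{J'}$.

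In cases 2 and 3 the base points are clearly negligible, so we count the points above them. In move C, each value of $g$ has the same bound in the proof of Lemma 3.1. This disposes of small $g$. It also disposes of case 3 for that move, since $\gcd(g,g')$ divides the nonzero integer $a\cdot a'$. For case 3 in move A, apply Lemma 3.2 to $x\cdot a$ and $x\cdot a'$.

A small link parameter $g'$ confines $x$ to the slab $|x\cdot a'|\ll P_xP_{a'}B^{-\delta}$. Forget the link coordinates, at a cost of $B^\varepsilon$. Then $x$ runs over $\mathbf Z^3$, $\mathbf Z^3\cap a^\perp$ or $\mathbf Za+g\mathbf Z^3$. Each has a basis of length $O(P_xB^{-\eta})$, so we can count by volume. By the cases already treated, we may assume $|a\times a'|\ge P_aP_{a'}B^{-\delta/2}$ in move B, and $|g|\ge GB^{-\delta/4}$ in move C. The slab then saves a factor $B^{\delta/2}$. ∎

## 4. Third step

The integer points in the fibre of $E$ over a base point form a lattice. We give it the norm in which each coordinate is divided by its size, and call it *skew* if its last minimum exceeds $B^{-\delta}$. The expected number of points of bounded norm is
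$$K=W_J/(W_{J'}GG'),$$
where the size of an absent parameter is taken to be 1.

**Proposition 4.1.** *The base points with a skew lattice are negligible, and so are the points of $\mathcal Y_J$ above them.*

By Lemma 3.3, we need only consider base points that are not exceptional.

### 4.1. Moves A, B and C

If no link is present, the lattice is never skew. In move C, for example, take $x=gv$ and $b=a\times v$, with $v$ running over the standard basis.

Otherwise, project the lattice to the coordinate $x$. We obtain a lattice $\Lambda\subset\mathbf Z^3$. The scaled norm is $O(B^\delta|x|/P_x)$, so in the skew case the last minimum of $\Lambda$ is $\gg P_xB^{-2\delta}$. This cannot happen in move A with a single link, since then $\Lambda\supset g\mathbf Z^3$ and $G\le P_xB^{-\eta/2}$.

*Move B.* Here $\det\Lambda\le|a||g'|$, so $\Lambda$ has a nonzero vector $v$ with
$$|v|\ll N=P_aG'B^{2\delta}/P_x.$$
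If $v\cdot a'=0$, the base point is exceptional of type 1. Otherwise $g'$ divides the nonzero integer $v\cdot a'$. Since $v\in a^\perp$, the number of possible $g'$ is
$$\ll B^\varepsilon(N+N^2/P_a)\ll G'B^{-\eta/2}.$$
For each, $\det\Lambda\gg P_aG'B^{-2\delta}$, so (L) gives $O(B^{2\delta}K)$ points above it.

*Moves A and C with two parameters.* We have $K=P_x^3/(GG')$ in move A and $K=P_x^3/(G^2G')$ in move C. In move C we also have $P_{a'}\le P_b\le P_aP_c$. Regularity gives, in both moves,
$$K\ge1,\qquad G\le P_xB^{-\eta/2},\qquad GG'\le P_x^2B^{-\eta/2},\qquad G'^{2/3}\le P_xB^{-\eta/3}.\tag{4.1}$$

Let $n\in\mathbf Z^3$ be a primitive normal to the plane of the first two minima of $\Lambda$, and write $n\cdot\Lambda=m\mathbf Z$. Then $\mu_3\asymp m/|n|$. Put $f'=\gcd(g',n\times a')$. Put $f=\gcd(g,n\times a)$ in move A, and $f=\gcd(g,n\cdot a)$ in move C.

Working one prime at a time, we see that $m\le\gcd(g,g')ff'$ and that $P_x^3/\det\Lambda\ll B^{O(\delta)}K$. Skewness therefore gives
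$$|n|\ll ff'B^{3\delta}/P_x .\tag{4.2}$$
By (L), there are $O(B^{O(\delta)}Kff'/(|n|P_x))$ points above the base point.

Each triple $(n,f,f')$ comes from $O(GG'/ff')$ pairs $(g,g')$. Both assertions will follow if, for fixed $a,a'$,
$$\sum_{(n,f,f')}\frac1{|n|}\ll P_xB^{-\eta/4}.\tag{4.3}$$
By (4.1) and (4.2), we have $|n|\ll f'$ and $|n|\ll N_0=GG'B^{3\delta}/P_x$. There are three kinds of terms.

* If $n=\pm a'$, then $f$ has $O(B^\varepsilon)$ values. The contribution is $O(B^\varepsilon G'/P_{a'})=O(B^\varepsilon P_x^{1/2})$. The case $n=\pm a$ in move A is symmetric.
* If $n\cdot a=0$ in move C, then $f$ has $O(G)$ values and $f'$ has $O(B^\varepsilon)$. Since $N_0\le P_aB^{3\delta}$, (L) gives $\sum1/|n|\ll B^{4\delta}$. The contribution is $O(GB^{5\delta})$.
* Any other $n$ allows $O(B^\varepsilon)$ pairs $(f,f')$. It lies in $\mathbf Za'+f'\mathbf Z^3$, a lattice with determinant $f'^2$ and $\mu_1\mu_2\ge f'$. Summing (L) over $N\ll f'\ll G'$ shows that there are $O(\min(N^3,\,G'+N^2\log B))$ such $n$ with $|n|\asymp N$. The contribution is $O(B^\varepsilon(G'^{2/3}+N_0))$.

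With (4.1), this proves (4.3).

### 4.2. Move D

By (3.1) and (L), every base point has $O(K)$ points above it, and $K\ge B^{2\eta}$. So we only have to count the skew base points.

A skew lattice has a nonzero vector of norm $O(B^\delta/K)$. Both its components are nonzero, because $ge\ne0$. Let $u,v$ be the primitive vectors proportional to them. Then $a,u,v,a'$ is a chain with $a\nparallel v$ and $u\nparallel a'$, and
$$|u|\ll P_bB^\delta/K=P_aP_{a'}B^\delta/P_c,\qquad |v|\ll P_cB^\delta/K .$$
Replace $b,c$ by $u,v$. If no vertex now has proportional neighbours, Lemma 3.1 bounds the number of configurations by $B^{2\delta+\varepsilon}W_{J'}/K$, which is negligible.

Otherwise $v=\pm a^+$, where $a^+\in J$ is the other neighbour of $a'$, or the analogous equality holds for $u$ at $a$. The two cases are treated in the same way, so we take the first.

Suppose $k\ge4$. Delete $a'$, and join $a$ to $a^+$ through $u$. By (2.2), no vertex of this shorter configuration has proportional neighbours. For $k\ge5$ this uses the conditions at distances 4 and 5. For $k=4$ it uses the eigenvector condition.

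Lemma 3.1 gives $O(B^\varepsilon W_{J'}P_u/(P_aP_{a'}^2))$ shorter configurations with $|u|\asymp P_u$. Each allows $O(1+P_{a'}^2/P_{a^+})$ vectors $a'$. The total is
$$\ll B^{\delta+\varepsilon}W_{J'}\Big(\frac1{P_{a'}P_c}+\frac{P_{a'}}{P_cP_{a^+}}\Big)\ll B^{\delta+\varepsilon-\eta}W_{J'},$$
because the last fraction is $1/G_{a'}$.

Suppose $k=3$. The degenerate case is $v\parallel su$, so $u$ lies on the conic $u\cdot su=0$. There are $O(P_u)$ such $u$ of size $P_u\ll P_aB^\delta$. Each allows $O(1+P_a^2/P_u)$ vectors $a$. This is negligible compared with $W_{J'}=P_a^3$. The proof of Proposition 4.1 is complete. ∎

## 5. Fourth step

Write $\hat y$ for the point obtained from $y$ by dividing each coordinate by its size.

**Proposition 5.1.** *Let $F_\infty$ be a compactly supported Lipschitz function on $T(\mathbf R)$. Let $F_{\rm fin}$ be a locally constant function on the points of $T$ whose vectors are primitive at every prime. Put $F(y)=F_\infty(\hat y)F_{\rm fin}(y)$. For regular sizes,*
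$$\sum_{y\in\mathcal Y_{\mathbf Z/k}}F(y)=\int_{T(\mathbf A)}F+o(P_1\cdots P_k).$$
*This is uniform in the sizes, and in $F_\infty$ when its support and Lipschitz norm are bounded.*

Here the implied constants in the definition of $\mathcal Y_J$ are chosen to accommodate the support of $F$.

Each of $Y_J^\circ$, $Y'$ and $E$ is the locus, in an affine variety, where a fixed tuple $\rho$ of multihomogeneous integer polynomials is nonzero. We take $\rho$ to consist of products of the quantities required to be nonzero at the various stages. Choose $M$ so that Lemma 2.3 holds over $\mathbf Z[1/M]$.

A *weight of level $L$* is a function $f(y)=f_\infty(\hat y)f_h(y)$ on the integral adelic points with $\rho(y)\not\equiv0\bmod p$ for all $p\nmid h$. We require the following.

* $M\mid h$ and $h\le L$, and both factors are bounded by $L$.
* $f_h$ depends only on $y\bmod h$, and vanishes unless $v_p(\rho(y))<v_p(h)$ for all $p\mid h$.
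* $f_\infty$ is $L$-Lipschitz, and vanishes unless $|\rho(\hat y)|\ge1/L$.

On $Y_J^\circ$ and $Y'$ we also require the support to respect the size and primitivity conditions of Section 3.

**Lemma 5.2.** *There are $C,\delta_J>0$ such that every weight $f$ of level $L$ on $Y_J^\circ$ satisfies*
$$\sum_{y\in\mathcal Y_J}f(y)=\int_{Y_J^\circ(\mathbf A)}f+O(L^CB^{-\delta_J}W_J).$$

*Proof.* We argue upwards from the last stage. By Lemma 3.1, we may assume that $L$ is at most a very small power of $B$. If the last stage is a point, there is nothing to prove.

For $k=3$, the last stage is $a\cdot sa=ge$, with $G\le P_aB^{-\eta}$. Detect the primitivity of $a$ away from $h$ by Möbius inversion. Divisors $m>B^\delta$ contribute $O(LB^{\varepsilon-2\delta}P_a^3)$, and the points with $e=0$ are negligible. For fixed $g\ne0$ and $m\le B^\delta$, the conditions on $a$ have period $|g|hm$. So we can replace the sum over $a$ by the adelic integral, with total error $O(L^CB^{3\delta}P_a^2G)$.

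As a function of $g$, the real factor of this integral is Lipschitz, and its factor at the primes dividing $h$ has period $h^C$. Both facts hold because $a\cdot sa$ is nondegenerate. At $p\nmid h$ the factor is $1-p^{-3}$ if $p\nmid g$, and $1-p^{-2}$ if $p\mid g$. The product of these is a constant times $\sum_{m\mid g}\psi(m)$, with $\psi(m)\ll m^{-2+\varepsilon}$. Summing over $g$ gives the result.

Now assume the formula for the base points in $Y'$. We deduce it for $Y_J^\circ=E\setminus Z$. The passage from $Y_{J'}^\circ$ to $Y'$ is the same argument for a trivial bundle.

Discard the exceptional and skew base points, using Lemma 3.3 and Proposition 4.1. Discard also those whose whole fibre violates (2.2). They lie on a fixed proper subvariety, so they are negligible by the induction hypothesis applied modulo a prime that is a small power of $B$. In the remaining fibres, take coordinates in a reduced basis. They range over a box with sides $\gg B^\delta$, in which the points violating (2.2) are negligible.

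For squarefree $m$ coprime to $h$, define $f_m$ on $E(\mathbf A)$ as follows. It agrees with $f$ at infinity and at the primes dividing $h$. At the other primes, replace the condition of avoiding $Z$ by the condition of lying on $Z$ modulo $m$. Then $f=\sum_m\mu(m)f_m$.

Fix $\delta_1>0$ much smaller than $\delta$ and than the exponent in the induction hypothesis. By Lemma 2.3(a), the restriction of $\rho$ to a fibre has zero set of codimension at least 2, and its content involves only primes dividing $h$. So Lemma 3.2 shows that the terms $m>B^{\delta_1}$ are negligible. For $m\le B^{\delta_1}$, split into residue classes and compare with an integral. Over a base point $y$, this gives
$$\sum_zf_m(y,z)=\int_{E_y(\mathbf A)}f_m+O\big((Lm)^CB^{-\delta}K\big).$$
Here the fibre measure gives $E_y(\mathbf A)/E_y(\mathbf Q)$ volume 1. By the product formula, it is the quotient of the canonical measures of $E$ and $Y'$.

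The fibre integral is $K$ times a weight of level $(Lm)^{O(1)}$ on $Y'$. Indeed, on the support of $f$, the Nullstellensatz provides minors of the linear system, of order equal to its rank, with scaled real size at least $L^{-O(1)}$ and with valuation $O(v_p(h))$ at $p\mid h$. Hence the real fibre varies with Lipschitz constant $L^{O(1)}$. Likewise, the finite integrals depend only on $y$ modulo $(hm)^{O(1)}$. At all other primes they equal 1.

We can now restore the discarded base points and apply the induction hypothesis. By Fubini's theorem we obtain $\sum_{m\le B^{\delta_1}}\mu(m)\int_{E(\mathbf A)}f_m$. Since $Z$ has codimension at least 2, we have $\int|f_m|\ll L^Cm^{-2+\varepsilon}W_J$. So the sum can be completed. ∎

*Proof of Proposition 5.1.* The open set $Y^\circ_{\mathbf Z/k}\subset T$ is defined by $a\times a'\ne0$ for the odd gaps that occur, and by $(g,g')\ne(0,0)$ for the moves with two parameters. By Lemma 3.3, all but a negligible set of points satisfy
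$$\gcd\rho(y)\le B^{C\delta},\qquad|\rho(\hat y)|\ge B^{-C\delta}.$$
Insert a Lipschitz cutoff for the second condition, and split according to the value of the gcd. This gives $B^{O(\delta)}$ weights of level $B^{O(\delta)}$. We now choose this $\delta$ small in terms of the exponent in Lemma 5.2, so that the total error is negligible. As $B\to\infty$, the cutoffs exhaust a subset of full measure in $T(\mathbf A)$, by Lemma 2.3(b). Dominated convergence finishes the proof. ∎

## 6. Fifth step

It remains to treat sizes that are not regular. Here we cannot afford to lose even one logarithm.

**Proposition 6.1.** *Let $\lambda$ be a linear form on $\mathbf R^k$ that is not proportional to $\sum t_j$. For large $B$, the number of points of $U(\mathbf Q)$ with*
$$\prod|x_j|\asymp B,\qquad|\lambda(\log|x_1|,\dots,\log|x_k|)|\ll\eta\log B$$
*is at most $\epsilon(\eta)B(\log B)^{k-1}$, where $\epsilon(\eta)\to0$ as $\eta\to0$.*

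### 6.1. Divisor sums

We use the method of Erdős and Shiu [Er, Sh] in the following uniform form.

**Lemma 6.2.** *Let $R\in\mathbf Z[z_1,\dots,z_r]$ be primitive, of bounded degree, with coefficients $X^{O(1)}$. Let $z$ run over a box with sides at least $X^\kappa$ and coordinates $X^{O(1)}$. For each prime $p$, let $w_p$ be a function on $\mathbf Z_p^r$ with $1\le w_p\le(1+v_p(R))^C$, whose value at $z$ is determined by $z\bmod p^{1+v_p(R(z))}$. Then the average of $\prod_pw_p(z)$ over the points with $R(z)\neq0$ is $\ll\prod_{p\le X}\int w_p$.*

*Proof.* The condition $p^j\mid R$ has measure $O(\min(p^{-1},p^{-cj}))$ for some $c>0$. Put $Y=X^{\kappa/5}$. List the prime factors of $R(z)$ with multiplicity in increasing order, and let $d$ be the longest initial product not exceeding $Y$.

Fix $d$ and a class modulo $d\operatorname{rad}(d)$. For $P\le Y$, Selberg's sieve bounds the proportion of $z$ in this class such that no prime $p<P$ with $p\nmid d$ divides $R(z)$. The bound is a constant times the product of the local densities.

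If $d\le Y^{1/2}$, then $R(z)/d$ has $O(1)$ prime factors, all exceeding $Y^{1/2}$. Summing the sieve bound gives the required estimate.

Otherwise let $P$ be the largest prime dividing $d$, with $X^{1/(u+1)}<P\le X^{1/u}$. Then
$$\prod_pw_p\le e^{O(u)}(1+v_P(d))^C\prod_{p<P}w_p .$$
Insert the factor $(d/Y^{1/2})^\beta\geq1$, where $\beta=Au/\log X$ and $A$ is a large constant. If $\beta\le c/2$, this changes each local integral by $O_A(\beta p^{-1}\log p)$, and the sum over the powers of $P$ is $O_A(1/P)$. The contribution is $O_A(e^{O(u)-\kappa Au/10}\prod_{p\le X}\int w_p)$, which is summable over $u$.

If $\beta>c/2$, then $P$ is bounded. There are $O(X^\varepsilon)$ such $d$, each with density $O(Y^{-c/2})$ and weight $O(X^\varepsilon)$. ∎

We attach a weight to each gap with primitive ends $a,a'$. For an even gap, put $D=|a\cdot a'|$ and $\theta=D/|a||a'|$. For an odd gap, put $D=\gcd(a\times a')$ and $\theta=|a\times a'|/|a||a'|$. Let $\ell=1+\log(1/\theta)$ and $\sigma(n)=\prod_{p\mid n}(1+1/p)$. Define
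$$w(a,a')=\begin{cases}\tau(D)\,\ell&\text{for a link},\\ (\tau(D)\,\ell)^C&\text{for an odd gap},\\ \sigma(D)^C&\text{for a longer even gap.}\end{cases}$$
The constant $C$ may increase at each move. Let $\nu(n)$ be the number of primes $p>B^\eta$ dividing $n$, and put $\tau^\flat(n)=2^{-\nu(n)}\tau(n)$.

In this section the sizes are arbitrary powers of 2, and we change the elimination in two ways. For $k=3$, we also eliminate the last vertex by move A. In the situation of move C with $P_b\le P_c^{4/3}$, we eliminate only $c$, and count this as a move B. So in move B all sizes are at most $P_x^{4/3}$.

**Lemma 6.3.** *In a move A, B or C, fix the vertices of $J'$. Sum the product of the weights of the destroyed gaps over the eliminated vectors. If $r$ of these gaps are links, the sum is*
$$\ll (W_J/W_{J'})(\log B)^r\,w(a,a'),$$
*where the last factor is 1 if $J'$ is empty. Replacing $\tau$ by $\tau^\flat$ in one link gains a factor $O(\eta)$.*

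*Proof.* When we apply Lemma 6.2, we first cut the region into boxes smaller by a small power of $P_x$. A proportion $O(\rho^{c}+P_x^{-c})$ of these boxes meet the set where a given polynomial of degree at most two is less than $\rho$ times its maximum. Also $\ell\ll\log 2P_x$ at every point. So the real factors can be averaged separately.

*Move A.* Let $R$ have one factor for each gap. For an even gap with other end $a'$, take $x\cdot a'$. For an odd gap, take $x\cdot u$ with $u\perp a'$ primitive. For the last vertex, take $x\cdot sx$ or a nonzero component of $x\times sx$, divided by its content.

The local integrals are $1+r/p+O(p^{-2})$. The only exception is when there are two links and $p\mid a\times a'$. They are then $1+O(1/p)$, and the excess is absorbed by $w(a,a')$.

*Move C.* Here $G\le P_c^{2/3}$, and the sum is empty unless $P_b\ll P_c^2$. For fixed $g$, the vector $x$ runs over $\mathbf Za+g\mathbf Z^3$, in a tube about $a$ of length $\asymp P_c$ and radius $\asymp|g|P_b/P_a\ge|g|P_c^{1/3}$. The tube has $O(P_cP_b^2/P_a^2)$ points, and Lemma 6.2 applies in a reduced basis.

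Take $R=x\cdot a'/\gcd(g,D)$ for an even gap, where $D$ belongs to the new gap. For an odd gap, take $R=x\cdot u/\gcd(g,D)$, where $u\perp a'$ is primitive and $a\cdot u=D$. The primes $p\nmid g$ behave as in move A. The other primes and the real factor contribute at most a bounded power of
$$\tau(\gcd(g,D))\,\sigma(g)\,\log(2+G/|g|).$$
By Hölder's inequality, the mean of this power over $|g|\ll G$ is $O(\sigma(D)^C)$.

*Move B without a link.* If the old gap is odd, $\gcd(x\times a')$ divides $a\cdot a'$. By (L), it is divisible by a given $m$ for $O(1+P_x^2/P_am)$ vectors $x$. Likewise $\theta(x,a')\le\rho$ for $O(1+\rho P_x^2/P_a)$ vectors. Cauchy's inequality gives the bound $(P_x^2/P_a)\sigma(a\cdot a')^C$.

If the old gap is even, write $x\cdot a'=DR(x)$, with $R$ primitive on $\mathbf Z^3\cap a^\perp$. Expand $\sigma(R)^C$ as a sum over the divisors of $R$, and apply (L) in the same way.

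*Move B with a link.* Write $x=mv_1+nv_2$ in a reduced basis of $\mathbf Z^3\cap a^\perp$, and put $M_i=P_x/|v_i|$. Then $M_1\gg P_x^{1/3}$. We have $x\cdot a'=D(\alpha m+\beta n)$ with $\gcd(\alpha,\beta)=1$, and
$$\theta(x,a')\asymp\theta(a,a')\,\frac{|\alpha m+\beta n|}{|\alpha|M_1+|\beta|M_2}.$$
The two primitive vectors with $n=0$ are harmless. If $\alpha=0$, we have an ordinary divisor sum over $n$.

Otherwise, apply Lemma 6.2 in the variable $m$, for each $0<|n|\ll M_2$. The average over $m$ is
$$\ll w(a,a')\log B\cdot\log(2+M_2/|n|)\cdot\frac{(\tau\sigma)(\gcd(\alpha,n))}{\sigma(\alpha)} .$$
The last fraction has bounded mean on every interval $1\le n\le N$, which gives the result.

Finally, using $\tau^\flat$ removes the term $1/p$ from the local integrals for $p>B^\eta$. This replaces one factor $\log B$ by $\eta\log B$. ∎

### 6.2. Proof of Proposition 6.1

There are finitely many sequences of moves, so fix one. We sum over the vectors in the order of their elimination. At each move we keep only the inequalities between sizes that its estimate requires.

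In a move D, fix $a,a'$ and the product $P_bP_c$. For each divisor $g$ of $a\cdot a'$, the conditions $|g|\ll G_b$ and $|e|\ll G_c$ give $|g|\ll G_b\ll|g|/\theta$. So $G_b\asymp2^i|g|$, with $O(\ell)$ choices for $i$. Each pair $(g,i)$ determines $P_b$ and $P_c$, and contributes $O(W_J/W_{J'})$ by (3.1). This produces exactly the weight of a link. We postpone the sum over $(g,i)$ until that link is destroyed.

The height condition fixes the first product $P_bP_c$ up to $O(1)$ choices. There remain $k-1$ variables:

* the size of each vertex eliminated by a move A, B or C;
* the product $P_bP_c$ in each later move D;
* the quantity $G_b$ for each link.

Each costs $O(\log B)$: trivially for the first two kinds, and by Lemma 6.3 for the third. The factors $W_J/W_{J'}$ multiply to $O(B)$. The total is therefore $O(B(\log B)^{k-1})$.

The logarithms of these variables are affine coordinates on the hyperplane $\sum t_j=\log B$, and $\lambda$ is not constant there. Consider the first variable to be summed on which $\lambda$ depends. When the others are fixed, its logarithm lies in an interval of length $O(\eta\log B)$. For a variable of the first two kinds, this gains $O(\eta)$.

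For a link, it confines $|g|$, for each $i$, to $O(1)$ intervals $[Q,QB^\eta]$. In a random divisor of $D$, the exponents of the primes are independent. The Kolmogorov–Rogozin inequality [Ro] says that if each of $n$ independent real variables has mass at most $1/2$ on every interval of a given length, then their sum has mass $O(n^{-1/2})$ on every such interval. Hence, uniformly in $Q$ and for any $N\geq1$,
$$\#\{g\mid D:\ Q\le g\le QB^\eta\}\ll\frac{\tau(D)}{\sqrt{1+\nu(D)}}\le N^{-1/2}\tau(D)+2^N\tau^\flat(D).$$
By Lemma 6.3 we gain $O(N^{-1/2}+2^N\eta)$. Now take $2^N=\eta^{-1/2}$. ∎

## 7. Conclusion and interpretation of the constants

### 7.1. The local densities

Take $H=\prod|x_j|$ in the coordinates of Section 2. The volume form of $T$ is the Leray form of its $k$ equations, and has degree 1 in each $x_j$. Peyre's local measure $\omega_{H,v}$ is obtained by dividing the measure of this form by $\prod|x_j|_v$, and then taking the quotient by the measure $\prod du_j/|u_j|_v$ on $\mathbf G_m^k$.

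So the primitive points of $T(\mathbf Q_p)$ push forward to $(1-1/p)^k\omega_{H,p}$. The factor $(1-1/p)^k$ is Peyre's convergence factor for $\operatorname{Pic}\overline V=\mathbf Z^k$. At the real place, the fibres contribute $2^ke^{\sum t_j}dt$, where $t_j=\log|x_j|$. For functions $\phi$ on $V(\mathbf A)$ and $\Psi$ on $\mathbf R^k$, integration over the primitive points therefore gives
$$\int_{T(\mathbf A)}\phi\,\Psi(t)=2^k\int_{V(\mathbf A)}\phi\,d\omega_H\int_{\mathbf R^k}\Psi(t)e^{\sum t_j}\,dt.\tag{7.1}$$

### 7.2. The effective cone

The classes $h_j$ are effective. So are the classes $h_{j-1}+h_{j+1}-h_j$ of the divisors $g_j=0$. Hence the dual of the effective cone is contained in $\mathcal C$.

Conversely, let $t$ be an interior point of $\mathcal C$ with distinct coordinates and sum 1. Proposition 5.1 gives equidistributed rational points with $|x_j|\asymp B^{t_j}$. For large $B$, some of them lie off any given effective divisor. The height attached to that divisor is bounded below at these points, so its class is nonnegative on $t$.

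Thus $\mathcal C$ is the dual of the effective cone, and $\alpha(V)$ in Theorem 1.1 is Peyre's constant $\alpha$. The Galois action on $\operatorname{Pic}\overline V$ is trivial, so the cohomological factor $\beta(V)$ is 1.

### 7.3. Conclusion

*Proof of Theorem 1.1.* Let $\phi$ be the product of a smooth function at the real place and a locally constant function at the finite places. Let $\psi,\chi\in C_c^\infty(\mathbf R)$, with $\chi\ge0$ and $\int\chi=1$. Consider
$$S=\sum_{x\in U(\mathbf Q)}\phi(x)\,\psi\Big(\log \frac{H(x)}B\Big).$$
Each point has $2^k$ primitive lifts to $T$. Insert the identity $1=\int\prod_j\chi(\log|x_j|-\xi_j)\,d\xi$, and put $P_j=e^{\xi_j}$.

For the $\xi$ that give regular sizes, apply Proposition 5.1 and (7.1). Their contribution is
$$\Big(\alpha(V)\int\phi\,d\omega_H\int\psi(u)e^u\,du+O(\eta)+o(1)\Big)B(\log B)^{k-1}.$$

On $U(\mathbf Q)$ we have $t_j\ge0$. Since $g_j\neq0$, we also have $t_{j-1}+t_{j+1}-t_j\ge-O(1)$. So the other $\xi$ involve only points at which one of the forms
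$$t_j,\qquad t_i-t_j,\qquad t_{j-1}+t_{j+1}-t_j$$
is $O(\eta\log B)$. By Proposition 6.1 they contribute $O(\epsilon(\eta)B(\log B)^{k-1})$.

Let $B\to\infty$ and then $\eta\to0$. This gives the asymptotic formula for $S$. By approximation, it extends to all continuous compactly supported functions on $V(\mathbf A)\times\mathbf R$. Any other anticanonical height differs from $H$ by a positive continuous function on $V(\mathbf A)$, so the formula holds for that height too. Summing over dyadic ranges of the height proves the theorem. ∎

*Proof of Theorem 1.2.* Draw a graph with a vertex for each plane and an edge for each equation. The variety is the product of those attached to the connected components. Each component is a cycle of length at least 3, a double edge or a path.

Cycles are covered by Theorem 1.1. A double edge gives a del Pezzo surface of degree 6 with rational points. This surface is toric, so the conjecture holds for it by [BT]; see [TTT, Theorem 1] for arbitrary metrics.

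For a path, smoothness again forces the matrices to be invertible, and we obtain the variety of chains $x_1,\dots,x_k$. The proof above applies with the following simplifications. There is no monodromy. The indices outside $[1,k]$ form two infinite gaps. These, and the gaps that merge with them, impose no condition and have weight 1. The functions $g_j$ and their conditions occur only for $1<j<k$, and $\sum t_j$ is replaced by $\sum(3-d_j)t_j$. In §6.2, the height fixes one size variable of the first move, whatever its type.

Finally, partial summation combines the asymptotic formulae for the factors, and Peyre's constant is compatible with products [FMT, Pe]. ∎
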